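# The complete asymptotic expansion of pulled fronts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the position and shape of a Fisher–KPP front have asymptotic expansions to all orders in $t^{-1/2}$ and $\log t$, as predicted by Graham. We identify the universal coefficients of the position and sum them in closed form. We obtain the same expansion for pushmi-pullyu fronts, for the maximum of a branching random walk, and for pulled fronts in parabolic systems without a comparison principle. In these three settings even the Ebert–van Saarloos $t^{-1/2}$ correction is new.

## 1. Introduction

Let $u_t=u_{xx}+u-u^2$, with initial data a compact perturbation of a step. The level sets of $u$ are located at
$$2t-\frac32\log t+\alpha_0-\frac{3\sqrt\pi}{\sqrt t}+\frac98(5-6\log2)\frac{\log t}{t}+\frac{\alpha_1}{t}+O(t^{-3/2+\eta})$$
for every $\eta>0$. The terms up to $\alpha_0$ are due to Bramson [9]. The $t^{-1/2}$ term was predicted by Ebert and van Saarloos [10] and proved by Nolen, Roquejoffre and Ryzhik [17]. The next term was predicted by Berestycki, Brunet and Derrida [7, 8]. Graham [14] proved it, with the error above. To our knowledge this is the best previous result, and three predictions have remained open.

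1. **All orders.** Graham [14] predicted an expansion in the terms $t^{-a}\log^bt$ with $b\le a$, whose leading logarithms are independent of the data.
2. **Universality across equations.** The main claim of [10] is that the $t^{-1/2}$ law also holds for systems, higher-order equations and difference equations. For branching random walks the position is known up to $o(1)$ (Aïdékon [1]). For higher-order equations and systems it is known up to a small bounded error, for open sets of data (Avery–Scheel [5], Avery [4]).
3. **The pulled–pushed transition.** An, Henderson and Ryzhik [2, §8] formally computed the vanishing corrections for a "pushmi-pullyu" front and suggested that they are universal. The position of such fronts is known up to $o(1)$ for special nonlinearities [2, 3], and up to $o(\log t)$ for general monostable ones (Giletti [12]).

We treat all three with one theorem.

### The form of the expansion

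Scale $x$ so that the critical decay rate is $1$. Let $\omega(\nu)$ be the growth rate of the mode $e^{-\nu x}$ under the linearization at $0$, in the frame moving at the front speed $c$. Thus
$$\omega(\nu)=D(\nu-1)^2+D_3(\nu-1)^3+\cdots,\qquad D>0. \tag{1}$$
The coefficient of the logarithmic delay is $\beta=\frac32$ for pulled fronts and $\beta=\frac12$ for pushmi-pullyu fronts. Define
$$\begin{aligned}
\beta=\tfrac32:&\quad C_*=3\sqrt{\pi/D},&&\theta=\tfrac{3}{4D}\big(5-6\log2+D_3/D\big),\\
\beta=\tfrac12:&\quad C_*=\tfrac12\sqrt{\pi/D},&&\theta=\tfrac{1}{4D}\big(2-2\log2+D_3/D\big).
\end{aligned} \tag{2}$$

Write $\|w\|_\nu=\operatorname{ess\,sup}\,(1+e^{\nu x})|w(x)|$. Call $w$ *steep* if $\|w\|_{1+\eta}<\infty$ for some $\eta>0$. In the sums below, $2a$ and $b$ are nonnegative integers.

**Definition.** A solution $u$ has a *complete expansion* about the front $\phi(x-ct)$ if there is a function $s(t)$ with the following properties.

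**(E1)** To all orders as $t\to\infty$,
$$s(t)\sim-\beta\log t+\sum_{a\ge0}\sum_{b\le a}s_{a,b}\frac{\log^bt}{t^a},\qquad
u(t,\cdot+ct+s(t))\sim\phi+\sum_{a\ge1}\sum_{b\le a-1}\phi_{a,b}\frac{\log^bt}{t^a}.$$
The second expansion holds in $\|\cdot\|_{1-\delta}$ for some small $\delta>0$, and the $\phi_{a,b}$ are smooth.

**(E2)** For $a>0$, the coefficients $s_{a,b}$ and $\phi_{a,b}$ are polynomials in $s_{1,0},\dots,s_{\lfloor a\rfloor,0}$. These polynomials do not depend on the solution.

**(E3)** The profiles $\phi_{a,\lfloor a\rfloor-1}$ do not depend on the solution, and
$$-\beta\log t+\sum_{a>0}s_{a,\lfloor a\rfloor}\frac{\log^{\lfloor a\rfloor}t}{t^a}
=-\beta\log(t-\theta\log t)-\frac{C_*}{\sqrt{t-\theta\log t}}. \tag{3}$$

Thus the data enter through at most one number per integer order. The leading logarithms are the Bramson and Ebert–van Saarloos terms evaluated at the time $t-\theta\log t$.

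### Results

**Theorem 1 (scalar equations).** Let $f\in C^\infty[0,1]$ satisfy $f(0)=f(1)=0$, $f>0$ on $(0,1)$, $f'(0)=1$ and $f'(1)<0$. Suppose that the minimal wave speed of $u_t=u_{xx}+f(u)$ is $c=2$. The minimal wave then satisfies $\phi(x)=(Ax+B+o(1))e^{-x}$ as $x\to+\infty$, with $(A,B)\ne(0,0)$. Put $\beta=\frac32$ if $A\neq0$, and $\beta=\frac12$ otherwise.

Every solution with $\mathbf 1_{x<-x_0}\le u(0,x)\le\mathbf 1_{x<x_0}$ for some $x_0$ has a complete expansion, with $D=1$ and $D_3=0$.

For example, $f(u)=u(1-u)(1+2u)$ has $\beta=\frac12$, and its front is at
$$2t-\frac12\log t+s_{0,0}-\frac{\sqrt\pi}{2\sqrt t}+\frac{1-\log2}{4}\,\frac{\log t}{t}+O(1/t).$$

**Theorem 2 (branching random walk).** Let each particle have a random number $\mathsf n\ge0$ of children, with possibly dependent displacements $y_1,\dots,y_{\mathsf n}$. Suppose that the intensity measure of the displacements has a density, and that for some $\eta>0$
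$$\mathbb E\sum_ie^{y_i}=1,\qquad \mathbb E\sum_iy_ie^{y_i}=0,\qquad \mathbb E\Big[e^{\eta\mathsf n}\Big(1+\sum_ie^{(1+\eta)y_i}\Big)\Big]<\infty.$$
Let $M_n$ be the maximal position in generation $n$. Then $u(n,x)=\mathbb P(M_n>x)$ has a complete expansion, with
$$c=0,\qquad\beta=\tfrac32,\qquad D=\tfrac12\mathbb E\sum_iy_i^2e^{y_i},\qquad D_3=\tfrac16\mathbb E\sum_iy_i^3e^{y_i}.$$

The two equalities in the hypothesis are the usual affine normalization.

Next consider a system, written in the moving frame:
$$u_t=\mathcal A(\partial_x)u+F(u),\qquad u\in\mathbb R^d. \tag{4}$$
Here $F$ is smooth and $F(u)=O(|u|^2)$. The real matrix polynomial $\mathcal A$ has degree $2m$, and the eigenvalues of $(-1)^m$ times its leading coefficient have negative real part. We use the spectral hypotheses of [4, 5].

- **(P1)** Zero is an algebraically simple eigenvalue of $\mathcal A(-1)$. Its continuation $\omega(\nu)$ as an eigenvalue of $\mathcal A(-\nu)$ satisfies (1). Apart from this zero, all eigenvalues of $\mathcal A(-\nu)$ with $\operatorname{Re}\nu=1$ have negative real part.
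- **(P2)** There is a stationary solution $\phi\ne0$ with $\phi=O(xe^{-x})$ at $+\infty$ and a limit $u_-$ at $-\infty$. For $\nu\in i\mathbb R$, the eigenvalues of $\mathcal A(\nu)+F'(u_-)$ have negative real part.
- **(P3)** Let $\mathcal L=\mathcal A(\partial_x)+F'(\phi)$. If $\mathcal Lw=\Lambda w$ with $\operatorname{Re}\Lambda\ge0$ and $\|w\|_1<\infty$, then $w=0$.

**Theorem 3 (systems).** Assume (P1)–(P3). For small $\delta>0$ there is $r_*>0$ with the following property. Every bounded solution of (4) with steep initial data that satisfies, for some $x_0$,
$$\limsup_{t\to\infty}\big\|u(t,\cdot-\tfrac32\log t+x_0)-\phi\big\|_{1-\delta}<r_* \tag{5}$$
has a complete expansion with $c=0$ and $\beta=\frac32$.

By the main theorems of [5] (scalar equations of any order) and [4] (reaction–diffusion systems), condition (5) holds, for each $r_*>0$, on a nonempty relatively open set of steep data.

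**Corollary.**

(a) In Theorems 1 and 2, let $u(t,x_h(t))=h$, where $0<h<\phi(-\infty)$. Then $x_h(t)-ct$ has an expansion of the same form as $s(t)$, with the same leading logarithms (3).

(b) Suppose $\theta\ne0$, as in Theorem 1. Replacing $u(t)$ by $u(t+t_0)$ turns $s_{a,b}$, for $a>0$, into a polynomial in $t_0$ of exact degree $\lfloor a\rfloor-b$. So no vanishing term of the position other than those in (3) is universal.

For a general decay rate $\lambda$, the position is $ct+s(t)/\lambda$, with $D=\lambda^2\omega''(\lambda)/2$ and $D_3=\lambda^3\omega'''(\lambda)/6$. For $\beta=\frac32$, the resulting $t^{-1/2}$ and $t^{-1}\log t$ coefficients are those predicted in [10] and [7]. We do not treat lattices, periodic media or pattern-forming fronts, and we make no claim that the full series converges.

### Method

We construct no approximate solution. The main step (§5) is a regularity theorem: if a solution stays near the front, its $k$-th time differences decay almost like $t^{-k}$, for every $k$. This expresses the shape in terms of the position (§6). It also lets us invert an exact Laplace identity, found and used formally by Berestycki, Brunet and Derrida [8]. Each inversion gains half a power of $t$ (§7). The coefficients are then computed algebraically (§8). The expansion of the resolvent in a square root (§4) follows an idea used for pulled fronts in [6].

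## 2. The abstract theorem

Let $E_\nu$ be the space of measurable $w:\mathbb R\to\mathbb R^d$ with $\|w\|_\nu<\infty$, complexified when needed. The translation $\tau_aw=w(\cdot-a)$ has norm at most $\max(1,e^{\nu a})$ on $E_\nu$. Put $\hat w(\nu)=\int e^{\nu x}w\,dx$.

Fix $\delta\in(0,\frac13]$, and set $X=E_{1-\delta}$ and $Y=E_{1+\delta}$. Let $X^\infty$ consist of the functions whose derivatives of all orders lie in $X$. Equivalently, $a\mapsto\tau_aw$ is smooth into $X$.

**(H1)** The map $Q=K+N:X\to X$ commutes with translations. Here $K$ is convolution with a matrix function $\kappa\in L^1((1+e^{(1+\delta)x})dx)$. The map $N:X\to Y$ is smooth, and it and each of its derivatives are bounded on bounded sets.

**(H2)** Near $\nu=1$ there is a nonvanishing analytic row vector $e^*(\nu)$ with $e^*(\nu)\hat\kappa(\nu)=e^{\omega(\nu)}e^*(\nu)$. Both $e^*$ and $\omega$ are real for real $\nu$, and $\omega$ satisfies (1).

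Define $J_\epsilon w=e^*(1-\epsilon)\hat w(1-\epsilon)$. This functional is bounded on $E_1$ for small $\epsilon$ with $\operatorname{Re}\epsilon>0$. On each $E_{1+\eta}$ it is analytic near $\epsilon=0$. It satisfies
$$J_\epsilon K=e^{\omega(1-\epsilon)}J_\epsilon,\qquad J_\epsilon\tau_a=e^{(1-\epsilon)a}J_\epsilon. \tag{6}$$

**(H3)** There is a nonzero $\phi=Q(\phi)\in X^\infty$. With $V=N'(\phi)$ and $L=K+V$:

- (a) $z-L$ is invertible on $E_1$ for $|z|\ge1$, $z\ne1$;
- (b) $1-L:X\to X$ is onto, with kernel spanned by $\phi'$;
- (c) $\varphi(\epsilon):=J_\epsilon N(\phi)$ vanishes at $0$ to order exactly $\iota\in\{0,1\}$.

Put $\beta=\frac32-\iota$. Choose $\nu_0\in(0,1-\delta)$ with $\hat\phi(\nu_0)\ne0$, and a real row vector $v$ such that $\Pi w:=v\,\hat w(\nu_0)$ satisfies $\Pi\phi=1$. Then $\Pi\tau_a=e^{\nu_0a}\Pi$ and $\Pi\phi'\ne0$.

**Theorem 4.** Assume (H1)–(H3). There is $r_*>0$ with the following property. Let $u_{n+1}=Q(u_n)$ for $n\ge n_0$, with $u_{n_0}$ steep. Suppose that there are numbers $m_n$ such that
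$$\begin{gathered}
\limsup_n\|\tau_{-m_n}u_n-\phi\|_X<r_*,\qquad m_n=-(\beta+o(1))\log n,\\
m_{n+1}-m_n\to0,\qquad\sup_{|j-n|\le\sqrt n}|m_j-m_n|=O(1).
\end{gathered} \tag{T}$$
Define $s_n$ for large $n$ by $\Pi u_n=e^{\nu_0s_n}$. Then (E1)–(E3) hold with $t=n$ and $c=0$.

We write the proof for $n_0=0$. Another value only changes the first index in the sums.

## 3. Sequences

We write $O_+(n^{-a})$ for a quantity that is $O(n^{-a+\eta})$ for every $\eta>0$. Sequences are extended by zero before their first index. Put $\nabla g_n=g_n-g_{n-1}$ and $\Delta g_n=g_{n+1}-g_n$. We use three classes.

- $\mathcal S^{-a}$ consists of the sequences with $\nabla^kg_n=O_+(n^{-a-k})$ for all $k\ge0$. A *symbol* is a member of some $\mathcal S^{-a}$.
- $\mathcal P$ consists of the sequences with a full asymptotic expansion $\sum_an^{-a}P_a(\log n)$, where $a\in\frac12\mathbb Z$ is bounded below and the $P_a$ are polynomials. These are symbols.
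- $\mathcal P_0\subset\mathcal P$ consists of those with an expansion $\sum_{i\ge0}c_in^{-1/2-i}$.

**Lemma 5 (chain rule).** Let $F$ be smooth on a convex set containing $U_{j-k},\dots,U_j$, with each derivative $O_+(1)$ there as a parameter $T\to\infty$. If $\nabla^iU=O_+(T^{-i})$ for $1\le i<k$, then
$$\nabla^kF(U)_j=\bar F_j\nabla^kU_j+O_+(T^{-k}),\qquad \bar F_j=\int_0^1F'(U_j-\vartheta\nabla U_j)\,d\vartheta.$$

*Proof.* Apply the Leibniz rule to $\nabla^{k-1}(\bar F\,\nabla U)$. For $1\le i\le k-1$ we have $\nabla^i\bar F=O_+(T^{-i})$. This follows by induction on $k$, applied to $F'$ and $U-\vartheta\nabla U$. ∎

**Lemma 6 (interpolation).** A symbol that is $O_+(n^{-a})$ lies in $\mathcal S^{-a}$. This remains true if differences at index $n$ are measured in norms $\|\cdot\|_{(n)}$, provided that $\|\cdot\|_{(j)}$ and $\|\cdot\|_{(n)}$ are equivalent up to a factor $O_+(1)$ for $n/4\le j\le n$.

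*Proof.* Let $A_k$ be the least $A\ge-a$ with $\nabla^kg=O_+(n^{A-k})$. The $A_k$ are bounded above, and $A_0=-a$. The discrete Taylor formula gives
$$\|\nabla^kg_n\|\le2i^{-1}\max\|\nabla^{k-1}g\|+i\max\|\nabla^{k+1}g\|,$$
with maxima over $[n-i,n]$. Taking $i\approx n^{1-\vartheta}$ yields $A_k\le\max(A_{k-1}+\vartheta,A_{k+1}-\vartheta)$ for all $\vartheta\in(0,1)$. If $A_k>A_{k-1}$, it follows that $A_{k+1}-A_k\ge\min(1,A_k-A_{k-1})$. Iterating contradicts boundedness. ∎

For $\operatorname{Re}p\ge0$ put, with principal branches,
$$\zeta=\sqrt p,\qquad\xi=\sqrt{1-e^{-p}},\qquad\ell=-\log p.$$
Near $0$, $\xi$ is an invertible analytic function of $\zeta$. For $g$ of subexponential growth put $\tilde g(p)=\sum_ne^{-pn}g_n$. Define $\nabla^{k/2}$ to be the convolution that multiplies $\tilde g$ by $\xi^k$.

If $g$ is a symbol, then $\tilde g=\xi^{-2k}\widetilde{\nabla^kg}$ for every $k$. So $\tilde g$ extends smoothly to $\Omega=\{\operatorname{Re}p\ge0\}\setminus2\pi i\mathbb Z$.

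The next lemma is a form of Darboux's method [11, Ch. VI]. It holds for sequences in a Banach space. Set
$$\gamma_c(y)=y\,\Gamma(1-c+y),$$
which is analytic near $y=0$.

**Lemma 7.** A sequence $g$ of subexponential growth lies in $\mathcal P$ if and only if both of the following hold:

- $\tilde g$ is smooth on $\Omega$;
- for each $M$, near $p=0$, $\tilde g$ is a finite combination of terms $\zeta^j\ell^b$ ($j\in\mathbb Z$) plus a $C^M$ function.

A term $n^{-c}P(\log n)$ contributes $\zeta^{2c-2}\tilde P(\ell)$ plus an analytic function of $p$, where $\tilde P$ is a polynomial with
$$\partial_\ell\tilde P=\gamma_c(\partial_\ell)P. \tag{7}$$
For $c\in\frac12+\mathbb Z$, the pure power $n^{-c}$ corresponds to $\Gamma(1-c)\zeta^{2c-2}$.

*Proof.* The classical expansion of the polylogarithm [11, §VI.8] reads
$$\sum_{n\ge1}n^{-c+y}e^{-pn}=\Gamma(1-c+y)\,p^{c-1}e^{y\ell}+\sum_{i\ge0}\zeta_{\rm R}(c-y-i)\frac{(-p)^i}{i!},\qquad|p|<2\pi,$$
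where $\zeta_{\rm R}$ is Riemann's zeta function. If $c$ is a positive integer, move $\Gamma(1-c+y)p^{c-1}$ from the first term to the second; this cancels the poles at $y=0$ in both. Applying $P(\partial_y)$ at $y=0$ gives (7).

The map $P\mapsto\tilde P$ is triangular and produces every $\zeta^j\ell^b$ modulo analytic functions. Finally, an $O(n^{-M-2})$ sequence has a $C^M$ transform, and a transform that is $C^M$ up to $i\mathbb R$ has coefficients $O(n^{-M})$. ∎

**Lemma 8.** For integers $k\ge-1$,
$$\nabla^{k/2}\mathcal P\subset\mathcal P,\qquad\nabla^{k/2}\mathcal S^{-a}\subset\mathcal P_0+\mathcal S^{-a-k/2}.$$

*Proof.* It suffices to treat $k=-1$. The first inclusion follows from Lemma 7.

For the second, $\nabla^{-1/2}g=d*g$, where $d(t)=\Gamma(t+\frac12)/(\sqrt\pi\,\Gamma(t+1))$. A sequence is a symbol exactly when all its iterates under $g\mapsto\nabla(ng)$ are bounded by one common power of $n$. This operation is a derivation for convolution, so $d*g$ is a symbol. By Lemma 6, it remains to show that $d*g\in\mathcal P_0+O_+(n^{1/2-a})$.

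The terms $j>n/2$ of $\sum_jd(n-j)g_j$ contribute $O_+(n^{1/2-a})$. For $j\le n/2$, write
$$d(n-j)=\sum_{i<I}d^{(i)}(n)\frac{(-j)^i}{i!}+O(j^In^{-1/2-I}),$$
where $I$ is the least nonnegative integer with $I\ge a-1$. The remainder contributes $O_+(n^{1/2-a})$. For $i<I$, the series $\sum_jj^ig_j$ converges with tail $O_+(n^{i+1-a})$. Since $d^{(i)}\in\mathcal P_0$ is $O(n^{-1/2-i})$, the claim follows. ∎

## 4. The linearization at the front

By (H3b), the map $w\mapsto((z-L)w,\Pi w)$ is an isomorphism $X\to X\times\mathbb C$ for $z$ near $1$. Write its inverse as $(h,\alpha)\mapsto S(z)h+\alpha w_z$, and put $S=S(1)$. Then $w_1$ is a nonzero multiple of $\phi'$.

Since $\tau_aN^{(k)}(\phi)(\tau_{-a})^{\otimes k}=N^{(k)}(\tau_a\phi)$ and $\ker\Pi$ is translation invariant, the conjugates of $S$ and $N^{(k)}(\phi)$ by $\tau_a$ depend smoothly on $a$ in norm. In particular these operators preserve $X^\infty$.

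Differentiating $J_\epsilon N(\tau_a\phi)=e^{(1-\epsilon)a}\varphi(\epsilon)$ at $a=0$ gives
$$J_\epsilon V\phi'=-(1-\epsilon)\varphi(\epsilon). \tag{8}$$
Let $\epsilon(\zeta)$ be the analytic solution of $\omega(1-\epsilon)=\zeta^2$ with
$$\zeta=\sqrt D\,\epsilon\Big(1-\frac{D_3}{2D}\epsilon+O(\epsilon^2)\Big). \tag{9}$$
Then $\operatorname{Re}\epsilon>0$ for small $p\ne0$ with $\operatorname{Re}p\ge0$. Put $\Psi h=J_0(h+VSh)$.

**Lemma 9.** We have $L^nh=R_nh+\rho_n(\Psi h)\phi'$. Here $\rho_n$ is a constant multiple of $(n+1)^{-1/2}$, and $\rho=0$ if $\iota=0$. For all $\eta>0$ and $k\ge0$,
$$\|\nabla^kR_n\|_{E_{1+\eta}\to X}\le C_{k,\eta}(n+1)^{-3/2-k}.$$

*Proof.* Let $z=e^p$, with $p\neq0$ small and $\operatorname{Re}p\ge0$, and let $\epsilon=\epsilon(\zeta)$. For $h\in E_{1+\eta}$ let $w=(z-L)^{-1}h\in E_1$. By (6), $J_\epsilon(z-K)w=0$, that is, $J_\epsilon(h+Vw)=0$. Since $w=S(z)h+(\Pi w)w_z$, we get
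$$(z-L)^{-1}h=S(z)h-\frac{J_\epsilon(h+VS(z)h)}{J_\epsilon Vw_z}\,w_z.$$
Because $w_z=w_1+O(\zeta^2)$, equation (8) shows that the denominator vanishes to order exactly $\iota$ in $\zeta$.

Hence $\sum_ne^{-pn}L^n=z(z-L)^{-1}$ is analytic in $\zeta$ near $0$, apart from a multiple of $\zeta^{-1}\phi'\otimes\Psi$ when $\iota=1$. It is smooth on $\Omega$ by (H3a), which also shows that $L^n$ grows subexponentially on $E_1$. By Lemma 7, $L^n$ has a full expansion in the powers $n^{-1/2-i}$, with the stated leading term. Taking differences of this expansion gives the bounds. ∎

The map $\Xi(U)=(\Pi U,Q(U)-U)$ is a diffeomorphism from a neighbourhood of $\phi$ in $X$ onto a product of balls about $(1,0)$. We take the neighbourhood so small that each derivative of $\Xi^{-1}$ is bounded. Note that $\Xi(\tau_a\phi)=(e^{\nu_0a},0)$. Define
$$H(U)=N(U)-VU,\qquad\text{so that}\qquad Q(U)=LU+H(U),\quad H'(\phi)=0.$$

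When $\iota=1$, the kernel $\rho$ is not summable. The following cancellation compensates for this.

**Lemma 10.** Let $\iota=1$. For all $U\in X$,
$$\Psi H(U)=J_0N(U)+J_0VS(Q(U)-U).$$
Near $\phi$ we have $J_0N(U)=b(U)(Q(U)-U)$. Here $b$ is a smooth $X^*$-valued map with bounded derivatives, and $b(\phi)=-J_0VS$.

*Proof.* From $H(U)=(Q(U)-U)+(1-L)U$ we get
$$SH(U)=S(Q(U)-U)+U-(\Pi U)w_1.$$
By (8), $J_0Vw_1=0$, and the first identity follows.

The function $G=J_0N\circ\Xi^{-1}$ vanishes when its second argument does, because $J_0N(\tau_a\phi)=e^a\varphi(0)=0$. So we may take
$$b(U)=\int_0^1\partial_2G\big(\Pi U,\vartheta(Q(U)-U)\big)\,d\vartheta.$$
Differentiating the resulting identity at $\phi$ gives $J_0V=b(\phi)(L-1)$. Composing with $S$ gives the value of $b(\phi)$. ∎

## 5. Regularity in time

Put $\|w\|_{(n)}=\|\tau_{-m_n}w\|_X$. By (T), these norms satisfy the hypothesis of Lemma 6. Also, for each fixed $i\in\mathbb Z$, the function $\tau_{-m_j}u_{j+i}$ is within $r_*$ of $\phi$ for large $j$.

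**Proposition 11.** If $r_*$ is small enough, then for every $k\ge0$,
$$\mu_k(n):=\|\nabla^ku_n\|_{(n)}=O_+(n^{-k}).$$

*Proof.* The case $k=0$ follows from (T). Let $k\ge1$ and assume the claim for smaller $k$. Fix $\gamma\in(0,\frac12)$ and put $\bar\mu_T=\max_{1\le j\le T}j^{k-\gamma}\mu_k(j)$. We will prove
$$T^{k-\gamma}\mu_k(T)\le\tfrac12\bar\mu_T+1\qquad\text{for all large }T. \tag{10}$$
This implies that $\bar\mu_T$ is bounded, which is the claim.

**Step 1: a fixed frame.** Fix $T$. Put
$$U_j=\tau_{-m_T}u_j,\qquad a_j=m_j-m_T,\qquad h_{-1}=U_0,\qquad h_j=H(U_j)\ \ (j\ge0),\qquad\psi_j=\Psi h_j.$$
Duhamel's formula and Lemma 9 give $U_n=(R*h)_{n-1}+(\rho*\psi)_{n-1}\phi'$.

Let $\chi_j=\chi(j/T)$, where $\chi$ is smooth with values in $[0,1]$, vanishes on $(-\infty,\frac13]$, and equals $1$ on $[\frac23,\infty)$. Then $\nabla^kU_T=\mathrm I+\mathrm{II}+(\mathrm{III}+\mathrm{IV})\phi'$, where
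$$\begin{aligned}
\mathrm I&=\nabla^kR*((1-\chi)h),&\mathrm{II}&=R*\nabla^k(\chi h),\\
\mathrm{III}&=\nabla^k\rho*((1-\chi)\psi),&\mathrm{IV}&=\nabla\rho*\nabla^{k-1}(\chi\psi),
\end{aligned}$$
all evaluated at $T-1$.

**Step 2: the distant past.** We have $N(U_j)=\tau_{a_j}N(\tau_{-m_j}u_j)$. Hence, for small $\eta>0$ and with $a_{-1}:=a_0$,
$$\|h_j\|_{1+\eta}\le C\big(1+e^{(1+\eta)a_j}\big). \tag{11}$$
For either value of $\beta$ this gives $\sum_{j<T}\|h_j\|_{1+\eta}=O(T^{3/2+2\eta})$. In $\mathrm I$ the kernel is $O(T^{-3/2-k})$. Since $\eta$ is arbitrary, $\mathrm I=O_+(T^{-k})$.

**Step 3: the recent past.** Call a family $c_{j,T}\ge0$, indexed by $T/4\le j<T$, *small* if:

- it is $O_+(1)$;
- it is bounded for $T-j\le\sqrt T$;
- $\limsup_Tc_{T-i,T}\le C_0r_*$ for each fixed $i$, where $C_0$ depends only on $Q,\phi,\Pi$.

For such a family,
$$\limsup_{T\to\infty}\sum_{T/4\le j<T}(T-j)^{-3/2}c_{j,T}\,(T/j)^k\le3C_0r_*. \tag{12}$$
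Indeed, the terms with $T-j>\sqrt T$ sum to $O_+(T^{-1/4})$, and the reverse Fatou lemma applies to the others. The right side of (12) does not depend on $k$.

By translation equivariance, each derivative of $H$ is bounded by $Ce^{C|a_j|}=O_+(1)$ on the convex hull of $U_{j-k},\dots,U_j$. Lemma 5, the Leibniz rule and the induction hypothesis give, in $Y$,
$$\nabla^k(\chi h)_j=\chi_j\bar H_j\nabla^kU_j+O_+(T^{-k}).$$
The first term has norm at most $c_{j,T}\mu_k(j)$, where $c_{j,T}=e^{|a_j|}\|\bar H_j\|$. This family is small, by (T) and $H'(\phi)=0$. So for large $T$,
$$\|\mathrm{II}\|_X\le C_1r_*T^{\gamma-k}\bar\mu_T+O_+(T^{-k}), \tag{13}$$
where $C_1$ depends only on $Q,\phi,\Pi$. If $\iota=0$, this proves (10) for small $r_*$.

**Step 4: the case $\iota=1$.** For large $j$, Lemma 10 gives
$$|\psi_j|\le C(1+e^{a_j})\mu_1(j+1)=O_+(T^{1/2})\,j^{-1/2}\mu_1(j+1).$$
The finitely many other $\psi_j$ are $O_+(T^{1/2})$ by (11). Therefore
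$$|\mathrm{III}|\le O_+(T^{-k})\Big(1+\sum_{1\le j\le T}j^{-1/2}\mu_1(j)\Big).$$
The sum is bounded if $k\ge2$. If $k=1$ it is at most $C\bar\mu_T$, since $\gamma<\frac12$. In both cases $T^{k-\gamma}|\mathrm{III}|=o(1)(1+\bar\mu_T)$.

For $\mathrm{IV}$, fix $j\in[T/4,T)$ and put $\tilde U_i=\tau_{-m_j}u_i$. For $j-k\le i\le j$, Lemma 10 and (6) give
$$\psi_i=b_j(\tilde U_i)\nabla\tilde U_{i+1},\qquad b_j(U)=e^{a_j}\big(b(U)+J_0\tau_{-a_j}VS\tau_{a_j}\big).$$
As in Step 3,
$$\nabla^{k-1}(\chi\psi)_j=\chi_j\,b_j(\tilde U_j)\nabla^k\tilde U_{j+1}+O_+(T^{-k}).$$
We have $\|b_j\|\le Ce^{C|a_j|}$. For fixed $T-j$ we have $a_j\to0$, so $b_j(U)\to b(U)-b(\phi)$ in norm, uniformly in $U$. Thus the family $\|b_j(\tilde U_j)\|$ is small. Since $|\nabla\rho_n|\le C(n+1)^{-3/2}$, the term $\mathrm{IV}$ satisfies a bound of the form (13). This proves (10). ∎

## 6. The shape is determined by the position

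For $j$ near $n$ we have $s_j=m_n+\nu_0^{-1}\log\Pi(\tau_{-m_n}u_j)$. Hence $|s_n-m_n|\le Cr_*$ for large $n$, and $s\in\mathcal S^0$ by Proposition 11 and Lemma 5.

Put $W_n=\tau_{-s_n}u_n$. Then $\Pi W_n=1$ and $\|W_n-\phi\|_X\le Cr_*$. With $\mathcal W=\Xi^{-1}(1,\cdot)$ and $r_*$ small, it follows that
$$W_n=\mathcal W(\tau_{-s_n}\Delta u_n). \tag{14}$$

Introduce variables $\sigma=(\sigma_1,\sigma_2,\dots)$, and give $\sigma_j$ weight $j$. On formal series in $\sigma$ with coefficients in $X^\infty$, define
$$\mathcal D\Phi(\sigma)=\tau_{\sigma_1}\Phi(\sigma_1+\sigma_2,\sigma_2+\sigma_3,\dots)-\Phi(\sigma),$$
where $\tau_{\sigma_1}$ is expanded in its Taylor series. The operator $\mathcal D$ raises weight by at least one. The Taylor coefficients of $\mathcal W$ at $0$ are built from $S$ and the $N^{(k)}(\phi)$, so they preserve $X^\infty$. Therefore the equation $\Phi=\mathcal W(\mathcal D\Phi)$ has a unique formal solution. It has constant term $\phi$ and does not depend on the orbit.

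Let $\Phi^{<M}$ be its part of weight less than $M$, and put $\sigma_j(n)=\Delta^js_n\in\mathcal S^{-j}$. We claim that for every $M$,
$$W_n=\Phi^{<M}(\sigma(n))+O_+(n^{-M})\quad\text{in }X. \tag{15}$$

This is trivial for $M=0$. Assume it for $M$. The sequence $u_n-\tau_{s_n}\Phi^{<M}(\sigma(n))$ is a symbol for the norms $\|\cdot\|_{(n)}$, by Proposition 11 and Lemma 5. It has size $O_+(n^{-M})$, so by Lemma 6 its first difference is $O_+(n^{-M-1})$. That is,
$$\tau_{-s_n}\Delta u_n=\mathcal D\Phi^{<M}(\sigma(n))+O_+(n^{-M-1}).$$
Substituting into (14) and using Taylor's formula gives (15) for $M+1$.

## 7. The Laplace identity and existence of the expansion

For $n\ge1$ put $G_n(\epsilon)=J_\epsilon N(u_n)$, and put $G_0(\epsilon)=J_\epsilon N(u_0)+e^{\omega(1-\epsilon)}J_\epsilon u_0$. These functions are analytic on a common small disc about $\epsilon=0$.

For $j$ near $n$ we have $G_j=e^{(1-\epsilon)m_n}J_\epsilon N(\tau_{-m_n}u_j)$. Proposition 11 and Lemma 5 therefore give, on that disc,
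$$|\nabla^kG_n(\epsilon)|\le C_k(n+1)^{-k}. \tag{16}$$
Here the decay of $e^{(1-\epsilon)m_n}$ absorbs the loss $n^\eta$.

By (15) and Lemma 6, for every $M$,
$$G_n(\epsilon)=e^{(1-\epsilon)s_n}\Big(\varphi(\epsilon)+\sum_{1\le k<M}\varphi_k(\epsilon;\sigma(n))+\mathcal S^{-M}\Big), \tag{17}$$
uniformly in $\epsilon$. Each $\varphi_k$ is a polynomial of weight $k$ in $\sigma$, analytic in $\epsilon$ and independent of the orbit.

**The identity.** Let $p$ be small with $\operatorname{Re}p>0$, and let $\epsilon=\epsilon(\zeta)$. By (6),
$$e^{-pn}J_\epsilon u_{n+1}=\sum_{j\le n}e^{-pj}G_j(\epsilon).$$
The $u_j$ are bounded in $X$, since $m_j$ is bounded above. So the $H(u_j)$ are bounded in $E_1$. Duhamel's formula and (H3a) then give $\|u_n\|_1\le e^{o(n)}$. Letting $n\to\infty$, we obtain the analogue of the identity of [8]:
$$\sum_{n\ge0}e^{-pn}G_n(\epsilon(\zeta))=0. \tag{18}$$

**Inversion.** Regard $\epsilon$ as an analytic function of $\xi$, and write
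$$G_n=\sum_{k<M}g_{k,n}\xi^k+\xi^MG^M_n(\xi).$$
By Cauchy's estimates, $g_k$, $G^M$ and the $\xi$-derivatives of $G^M$ satisfy (16) on a smaller disc. By (18) and summation by parts, for any $j\ge0$,
$$\sum_{k<M}\xi^{k-\iota}\tilde g_k(p)=-\xi^{M-\iota-2j-4}\sum_ne^{-pn}\nabla^{j+2}G_n^M(\xi). \tag{19}$$
Viewed as a function of independent variables $(p,\xi)$, the last sum has bounded derivatives up to order $j$. Each total $p$-derivative of the right side costs at most a factor $|\xi|^{-2}$. So for $M>4j+5$, the function (19) is $O(|p|^j)$ and is $C^j$ up to the boundary near $p=0$. Its left side is smooth on $\Omega$. Hence
$$\sum_{k<M}\nabla^{(k-\iota)/2}g_k=O(n^{-j}). \tag{20}$$
By Lemmas 6 and 8, the left side of (20) lies in $\mathcal S^{-j}$.

**Bootstrap.** For $a\ge0$ let $\mathcal C(c,a)=\mathcal S^{-c}\cap(\mathcal P+\mathcal S^{-c-a})$. Then
$$\mathcal C(c,a)\,\mathcal C(c',a)\subset\mathcal C(c+c',a),\qquad\Delta\mathcal C(c,a)\subset\mathcal C(c+1,a).$$
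We prove by induction on $a\in\{0,\frac12,1,\dots\}$ that
$$s\in\mathcal C(0,a),\qquad e^s\in\mathcal C(\beta,a). \tag{21}$$
This holds for $a=0$ by §6 and (T).

Assume (21), and expand (17) in $\xi$. Then every $g_k$ lies in $\mathcal C(\beta,a)$. Since $\varphi=c_0\xi^\iota+\cdots$ with $c_0\ne0$, we also have
$$g_\iota-c_0e^s\in\mathcal C(\beta+1,a),\qquad\text{and}\qquad g_0\in\mathcal C(\beta+1,a)\ \text{ if }\iota=1.$$
Solve (20), with $j$ large, for $g_\iota$, and apply Lemma 8 to the other terms. This gives
$$e^s\in\mathcal P+\mathcal S^{-\beta-a-1/2}.$$

When $a=0$ only the second inclusion of Lemma 8 is needed, so $e^s\in\mathcal P_0+\mathcal S^{-\beta-1/2}$. Since $e^{s_n}=n^{-\beta+o(1)}$, this forces
$$e^{s_n}=e^{\alpha_0}n^{-\beta}(1+v_n),\qquad\alpha_0\in\mathbb R,\quad v\in\mathcal S^{-1/2}.$$
For general $a$ we have shown that $v\in\mathcal P+\mathcal S^{-a-1/2}$. Taylor expansion of $\log(1+v)$ now gives (21) for $a+\frac12$.

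Thus $s\in\mathcal P$, and there are polynomials $P_a$ such that, with $t=n$,
$$s\sim-\beta\log t+\alpha_0+r,\qquad r=\sum_{a\ge1/2}t^{-a}P_a(\log t). \tag{22}$$
By (15) and (17), $W_n$ and all the $g_k$ also have full expansions.

## 8. The coefficients

**A formal equation.** For a formal series $g=\sum_ct^{-c}P_c(\log t)$, define
$$\mathcal Tg=\sum_c\zeta^{2c-2}\gamma_c(\partial_\ell)P_c(\ell),$$
and extend $\mathcal T$ linearly over power series in $\zeta$. By (7), $\mathcal Tg$ is the $\ell$-derivative of the expansion of $\tilde g(p)$ as $p\downarrow0$. The function (19) is $O(|p|^j)$ with $j$ arbitrary, so $\mathcal TG=0$.

Testing on $t^{-c+y}$ gives two rules:
$$\mathcal T\partial_t=\zeta^2\mathcal T,\qquad\gamma_c(\partial_\ell)\,e^{y\ell}=e^{y\ell}\,\gamma_c(\partial_\ell+y).$$

Formally $\sigma_j=(e^{\partial_t}-1)^js$. So (17) becomes
$$G=e^{(1-\epsilon)s}\big(\varphi(\epsilon)+\varphi^{(1)}(\epsilon)\,\partial_ts+\mathcal R\big),$$
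where $\varphi^{(1)}$ is an analytic coefficient and $\mathcal R$ is a series of monomials of weight at least $2$ in $\partial_ts,\partial_t^2s,\dots$. The middle term is a multiple of $\partial_te^{(1-\epsilon)s}$. Under $\mathcal T$ it merely replaces $\varphi$ by
$$\varphi_*=\varphi+\frac{\zeta^2\varphi^{(1)}}{1-\epsilon},$$
which still vanishes to order $\iota\le1$. Write
$$e^{(1-\epsilon)r}=\sum_{a\ge0}t^{-a}B_a(\epsilon,\log t),\qquad e^{(1-\epsilon)r}\mathcal R=\sum_{a\ge2}t^{-a}F_a(\epsilon,\log t).$$
Dividing $\mathcal TG=0$ by $\varphi_*e^{(1-\epsilon)\alpha_0}\zeta^{2\beta-2}e^{\beta\epsilon\ell}$ gives
$$\sum_{a\ge0}\zeta^{2a}\,\gamma_{a+\beta}(\partial_\ell+\beta\epsilon)\big[B_a+F_a/\varphi_*\big](\epsilon,\ell)=0. \tag{23}$$

**Degrees and free constants.** Let $a>0$, and suppose that $\deg P_{a'}\le a'$ for all $a'<a$. Then:

- $B_a(0,\cdot)-P_a$ is determined polynomially by the earlier $P_{a'}$, and has degree at most $a$ in $\ell$;
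- for $a'<a$, $B_{a'}$ has degree at most $a'$;
- for $a'<a+2$, $F_{a'}$ depends only on the $P_{a''}$ with $a''\le a'-2$, and has degree at most $a'-2$.

The coefficient of $\zeta^{2a}$ in (23) involves $F_{a'}$ only for $a'\le a+\frac12$. It therefore says that $\gamma_{a+\beta}(\partial_\ell)B_a(0,\cdot)$ is a polynomial of degree at most $a-\frac12$, determined by the earlier $P_{a'}$.

If $a\notin\mathbb Z$, then $a+\beta$ is a positive integer and $\gamma_{a+\beta}(0)\ne0$. So $P_a$ is determined, and $\deg P_a\le a$.

If $a\in\mathbb Z$, then $\gamma_{a+\beta}$ has a simple zero at $0$, and the known polynomial has degree at most $a-1$. So $P_a$ is determined up to its constant term, and again $\deg P_a\le a$.

In (15), a monomial of weight $k$ produces only terms $t^{-a}\log^bt$ with $b\le a-k$. This proves (E1) and (E2). It also shows that $\phi_{a,\lfloor a\rfloor-1}$ is determined by the leading logarithms of $s$. It remains to prove (3).

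**Leading logarithms.** Put $A(x)=\sum_{k\ge1}s_{k,k}x^k$ and $C(x)=\sum_{k\ge0}s_{k+1/2,k}x^k$. Let $e_k(\epsilon)$ and $f_k(\epsilon)$ be the coefficients of $\ell^k$ in $B_k$ and $B_{k+1/2}$. Then
$$\sum_ke_kx^k=e^{(1-\epsilon)A},\qquad\sum_kf_kx^k=(1-\epsilon)\,C\,e^{(1-\epsilon)A}.$$

Take the coefficient of $\ell^k$ in (23), modulo $\zeta^{2k+3}$. The $F_a$ do not contribute, since they contain $\ell^k$ only for $a\ge k+2$. With $y=\beta\epsilon$ we obtain
$$\gamma_{k+\beta}(y)\,e_k+\zeta\,\gamma_{k+\beta+1/2}(y)\,f_k+\zeta^2(k+1)\Gamma(-k-\beta)\,e_{k+1}(0)=O(\epsilon^3). \tag{24}$$
The order $\epsilon$ of (24) determines $s_{k+1/2,k}$, and the order $\epsilon^2$ then determines $s_{k+1,k+1}$. So it suffices to exhibit one solution of (24).

Try $A=-\beta\log(1-\theta x)$ and $C=-C_*(1-\theta x)^{-1/2}$. With $(c)_k$ the rising factorial,
$$e_k=(\beta-y)_k\frac{\theta^k}{k!},\qquad f_k=-C_*(1-\epsilon)\big(\beta+\tfrac12-y\big)_k\frac{\theta^k}{k!}.$$
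Since $(c)_k\Gamma(1-c-k)=(-1)^k\Gamma(1-c)$, the left side of (24) equals $(-\theta)^k/k!$ times
$$y\,\Gamma(1-\beta+y)-C_*\zeta(1-\epsilon)\,y\,\Gamma(\tfrac12-\beta+y)-\theta\zeta^2\,\Gamma(1-\beta).$$
This expression does not depend on $k$. By (9), it is $O(\epsilon^3)$ exactly when $C_*$ has the value in (2) and
$$\frac{D\theta}{\beta}=1+\frac{D_3}{2D}+\beta\Big[\frac{\Gamma'}{\Gamma}(1-\beta)-\frac{\Gamma'}{\Gamma}\big(\beta+\tfrac12\big)\Big].$$
The bracket is $1-2\log2$ for $\beta=\frac32$, and $-2\log2$ for $\beta=\frac12$. This gives the value of $\theta$ in (2). Setting $x=t^{-1}\log t$ gives (3), and Theorem 4 is proved. ∎

**Proof of the Corollary.** (a) In both theorems $\phi'<0$, so $x_h(t)-ct-s(t)\to\phi^{-1}(h)$. Apply the implicit function theorem to a truncation of the shape expansion. This expands the difference to any order, and only terms with $b\le a-1$ follow the constant.

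(b) Re-expand $s(t+t_0)$. The coefficient of $t^{-a}$, for $a>0$, is a polynomial in $(\log t,t_0)$ of total degree at most $\lfloor a\rfloor$. By (3), its part of degree $\lfloor a\rfloor$ is the coefficient of $t^{-a}$ in
$$-\beta\log(t+t_0-\theta\log t)-C_*(t+t_0-\theta\log t)^{-1/2}.$$
This is a nonzero multiple of $(\theta\log t-t_0)^{\lfloor a\rfloor}$. ∎

## 9. Applications

### 9.1 A criterion for the spectral hypotheses

**Lemma 12.** Assume (H1), and let $0\ne\phi=Q(\phi)\in X^\infty$. Suppose:

1. $Lw(x)=\int k(x,y)w(x-y)\,dy$, where $x\mapsto k(x,\cdot)$ is continuous from $[-\infty,\infty]$ to $L^1((1+e^{(1+\delta)y})dy)$, and $k(+\infty,\cdot)=\kappa$.
2. All eigenvalues of $\hat k(-\infty,\nu)$ for $\operatorname{Re}\nu=0$, and of $\hat\kappa(\nu)$ for $\operatorname{Re}\nu=1$, lie in the open unit disc, with one exception. The exception is an algebraically simple eigenvalue $1$ of $\hat\kappa(1)$, whose continuation $e^{\omega(\nu)}$ satisfies (1).
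3. The only zero of $\det(1-\hat\kappa(\nu))$ in $|\operatorname{Re}\nu-1|\le\delta$ is $\nu=1$.

Then (H2) holds, and:

(a) $z-L$ is Fredholm of index $0$ on $E_1$ for $|z|\ge1$, $z\ne1$. Also $1-L$ is Fredholm of index $1$ on $X$.

(b) If $w\in X$ and $(1-K)w=g\in Y$, then $w-\mathbf 1_{x>0}w_\infty\in Y$, where
$$w_\infty(x)=-\operatorname*{Res}_{\nu=1}\frac{e^{-\nu x}e(\nu)\,J_{1-\nu}g}{1-e^{\omega(\nu)}}.$$
Here $e(\nu)$ is the right eigenvector with $e^*e=1$. Thus $w\in E_1$ if and only if $J_0g=0$, and $w\in Y$ if and only if $J_\epsilon g=O(\epsilon^2)$.

(c) If $L$ has no eigenvalue with $|z|\ge1$ on $E_1$, then (H3) holds with $\iota=0$.

Condition 3 follows from condition 2 for small $\delta$, by the Riemann–Lebesgue lemma.

*Proof.* (H2) follows from analytic perturbation theory.

(a) Conjugate $L$ by the weight $1+e^{\nu x}$, for $\nu\in\{1-\delta,1\}$. This gives an operator on $L^\infty$ whose kernel is continuous from $[-\infty,\infty]$ to $L^1$, with limits $k(-\infty,y)$ and $e^{\nu y}\kappa(y)$. It differs by a compact operator from the direct sum of the two half-line Wiener–Hopf operators with these kernels. To see this, approximate the kernels in $L^1$ by test functions and use the Arzelà–Ascoli theorem.

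By Gohberg and Krein [13], for $z\neq0$ such a half-line operator subtracted from $z$ is Fredholm when the determinant of its symbol does not vanish. On the right half-line its index is minus the winding number of that determinant. So $z-L$ is Fredholm on $E_1$ for the stated $z$, and has index $0$ by continuation from large $z$.

For $z>1$ close to $1$, the double zero in condition 3 splits into two simple zeros of $\det(z-\hat\kappa)$, one on each side of $\operatorname{Re}\nu=1$. By the argument principle, passing from $E_1$ to $X$ raises the index by one. By condition 3, the index on $X$ is unchanged as $z\downarrow1$.

(b) By Wiener's lemma, $1-K$ has convolution inverses $1+r_\pm*$ on the spaces $e^{-(1\pm\delta)x}L^\infty$. Shifting the line of Laplace inversion gives
$$r_--r_+=-\operatorname*{Res}_{\nu=1}\,e^{-\nu x}(1-\hat\kappa(\nu))^{-1}.$$
Now $w=g+r_-*g$, while $g+r_+*g=O(e^{-(1+\delta)x})$. Near $\nu=1$, the matrix $(1-\hat\kappa)^{-1}$ equals $e\,e^*/(1-e^\omega)$ plus an analytic function. This gives the formula.

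(c) (H3a) follows from (a). By (b) with $g=Vw$, the functional $J_0V$ is injective on the kernel of $1-L$ in $X$. So this kernel is spanned by $\phi'$, and $1-L$ is onto because its index is $1$. By (8), $\varphi(0)\ne0$. ∎

### 9.2 Proof of Theorem 2

Let $u_n(x)=\mathbb P(M_n>x)$. Then $u_0=\mathbf 1_{x<0}$ and $u_{n+1}=Q(u_n)$, where
$$Q(u)(x)=1-\mathbb E\prod_i\big(1-\Theta(u(x-y_i))\big).$$
Here $\Theta\in C_c^\infty(\mathbb R)$ is the identity near $[0,1]$ and satisfies $|1-\Theta|\le e^{\eta/2}$.

Let $\kappa$ be the density of the intensity measure. The function $1-\prod_i(1-\Theta(v_i))-\sum_iv_i$ vanishes to second order at $0$. So each term in $N$, or in one of its derivatives, is bounded using at least two factors from $X$. Since $2(1-\delta)\ge1+\delta$, the $k$-th derivative of $N$, on bounded sets and at the point $x$, is bounded by
$$C_k\,\mathbb E\Big[\mathsf n^{k+2}e^{\eta\mathsf n/2}\min\big(1,e^{-(1+\delta)(x-\max_iy_i)}\big)\Big].$$
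The moment assumption then gives (H1) for $\delta\le\min(\eta,\frac13)$.

Strict convexity of $\omega=\log\hat\kappa$ gives $\mathbb E\mathsf n>1$. Let $q_0<1$ be the extinction probability, and put $m_n=-\frac32\log n$. Our assumptions imply those of the following two results.

- Aïdékon [1, Theorem 1.1]: $u_n(m_n+x)\to\phi(x)=1-\mathbb E\exp(-Ze^{-x})$, where $Z\ge0$ is finite and is positive exactly on survival.
- The uniform tail bound ([1]; [16, Theorem 4.1]): $u_n(m_n+x)\le C(1+x)e^{-x}$ for $x\ge0$.

By monotonicity the convergence is uniform, and by the tail bound it holds in $X$. So (T) holds and $Q(\phi)=\phi$. The formula for $\phi$ gives $\phi'<0$ and $|\phi^{(k)}|\le C_k\phi$, so $\phi\in X^\infty$.

The linearization is
$$Lw(x)=\mathbb E\sum_iw(x-y_i)\prod_{j\ne i}\big(1-\phi(x-y_j)\big).$$
Condition 1 of Lemma 12 follows by dominated convergence. The nonnegative kernel $k(-\infty,\cdot)$ has mass $\mathbb E[\mathsf n\,q_0^{\mathsf n-1}]<1$. Since $e^y\kappa(y)$ is a centred probability density, condition 2 follows, with the stated $D$ and $D_3$.

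It remains to exclude eigenvalues. We have $N(\phi)<0$, so Lemma 12(b) gives $\phi\sim Axe^{-x}$ with $A>0$. The function $\phi-L\phi$ is the probability that at least two events occur, among conditionally independent events of probabilities $\phi(x-y_i)$. It is therefore positive and nonincreasing. Hence for each $x_1$ there is $c_1>0$ with $L\phi\le(1-c_1)\phi$ on $(-\infty,x_1]$.

Suppose $Lw=zw$ with $|z|\ge1$ and $0\ne w\in E_1$. Normalize so that $\|w/\phi\|_\infty=1$, and choose $x_1$ with $|w|\le\phi/2$ on $[x_1,\infty)$. On $(-\infty,x_1]$ we have
$$|w|\le L|w|\le L\phi\le(1-c_1)\phi,$$
which contradicts the normalization. So Lemma 12(c) and Theorem 4 apply. ∎

### 9.3 Proof of Theorem 3

Take $r_*<1$. By (5), $|u|\le\|\phi\|_\infty+1$ from some integer time on. The solution is still steep at that time, by Duhamel's formula and Gronwall's inequality. We start the orbit there, and modify $F$ outside this range so that it has compact support.

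**Hypotheses (H1) and (H2).** Let $Q_h$ be the time-$h$ map of (4), with $h=1/q$ and $q\in\mathbb N$. Let $K_t=e^{t\mathcal A(\partial_x)}$; its kernel is integrable against every exponential, locally uniformly in $t$. Duhamel's formula gives
$$Q_h(u_0)=K_hu_0+\int_0^hK_{h-t}F(u(t))\,dt.$$
Since $F$ vanishes to second order, $u\mapsto F(u)$ is smooth from $X$ to $Y$, with derivatives bounded on bounded sets. This gives (H1). Parabolic smoothing gives $\phi\in X^\infty$.

Condition 1 of Lemma 12 follows from the Dyson series for $L=e^{h\mathcal L}$ and dominated convergence. Condition 2 follows from (P1) and (P2), with $h\omega$ in place of $\omega$. A value of $\delta$ that gives condition 3 for $h=1$ gives it for every $h=1/q$.

**Hypothesis (H3).** By Lemma 12(a), the relevant eigenspaces of $L$ are finite-dimensional. They consist of smooth functions and are invariant under $e^{t\mathcal L}$. So each is spanned by eigenfunctions of $\mathcal L$, with eigenvalues $\Lambda$ satisfying $e^{h\Lambda}=z$. For $|z|\ge1$, $z\ne1$, these are excluded from $E_1$ by (P3).

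For $z=1$, let $w\in X$ be such an eigenfunction with $\Lambda\ne0$. The function $w_\infty$ of Lemma 12(b) is fixed by every $K_t$, because $e^{t\omega(\nu)}-1$ has a double zero at $\nu=1$. Also $e^{t\mathcal L}-K_t$ maps $X$ to $Y$. Hence $(e^{t\Lambda}-1)w\in Y$ for all $t>0$. So $w\in Y$, and $w=0$ by (P3).

Using (P3) only for $\Lambda\ne0$, we have proved (H3a) and
$$\ker(1-L)=\ker\mathcal L\quad\text{in }X. \tag{25}$$
Now (P3) for $\Lambda=0$ and Lemma 12(c) give (H3) with $\iota=0$.

**Real times.** Theorem 4 with $h=1$ gives (E1)–(E3) along the integers. In particular $u(t,\cdot-\beta\log t+s_{0,0})\to\phi$ in $X$ along the integers. By Lipschitz dependence on the data, the same holds along the reals. So (T) holds for every step $1/q$, whatever the corresponding value of $r_*$.

Define $s(t)$ by $\Pi u(t)=e^{\nu_0s(t)}$, and put $W(t)=\tau_{-s(t)}u(t)$. Theorem 4 expands $(s,W)$ along each set $q^{-1}\mathbb N$. These sets all contain $\mathbb N$, so the expansions, written in $t$, have the same coefficients. For $\vartheta\in[0,1]$,
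$$s(n+\vartheta)=s(n)+\nu_0^{-1}\log\Pi Q_\vartheta(W(n)),\qquad W(n+\vartheta)=\tau_{s(n)-s(n+\vartheta)}Q_\vartheta(W(n)).$$
Taylor's formula gives expansions of these quantities in $n$, uniformly in $\vartheta$. Their coefficients are continuous in $\vartheta$, since they are built from solutions of linear parabolic equations with data in $X^\infty$. For rational $\vartheta$ they agree with the common series re-expanded at $t=n+\vartheta$. By continuity they agree for all $\vartheta$. So (E1) holds along the reals. ∎

### 9.4 Proof of Theorem 1

In the frame of speed $2$ the equation has the form (4), with $\mathcal A(\partial_x)=(\partial_x+1)^2$ and $F(u)=f(u)-u$. Conditions (P1) and (P2) hold, with $\omega(\nu)=(\nu-1)^2$.

**Hypothesis (H3).** Suppose $\mathcal Lw=\Lambda w$ with $w\in E_1$, $\operatorname{Re}\Lambda\ge0$ and $\Lambda\ne0$. Then $v=e^xw$ is a bounded solution of
$$v''+(f'(\phi)-1)v=\Lambda v.$$
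It decays exponentially at both ends, so it lies in $L^2$. The operator on the left is self-adjoint. It is nonpositive, because it annihilates the positive function $-e^x\phi'$. Hence $w=0$, and §9.3 gives (H3a) and (25).

Since $f'(1)<0$, the solutions of $\mathcal Lw=0$ that are bounded at $-\infty$ form a one-dimensional space. With Lemma 12(a), this gives (H3b). Lemma 12(b), applied to $(1-K)\phi=N(\phi)$, gives $\iota=0$ if $A\neq0$ and $\iota=1$ otherwise.

**Hypothesis (T).** Return to the original frame and normalize $\phi(0)=\frac12$. Let $u^{\rm H}$ be the solution with data $\mathbf 1_{x<0}$, and define $x^{\rm H}(t)$ by $u^{\rm H}(t,x^{\rm H}(t))=\frac12$. We use three known facts.

- *Steepness* ([15]; Sturm's zero-number argument gives it for any such $f$). The function $u^{\rm H}(t,\cdot)$ is decreasing. At each level, its slope $|u^{\rm H}_x|$ is nonincreasing in $t$ and is at least the slope of $\phi$ at that level.
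- *Convergence in shape* [18, 19]. There is $m(t)$ with $u(t,\cdot+2t+m(t))\to\phi$ uniformly.
- *Rough location* [12, Theorem 1]. $x^{\rm H}(t)=2t-(\beta+o(1))\log t$.

The solution $u$ lies between two translates of $u^{\rm H}$, so $2t+m(t)=x^{\rm H}(t)+O(1)$. Steepness gives $u^{\rm H}(t,x^{\rm H}+x)\le\phi(x)$ for $x\ge0$, and the reverse inequality for $x\le0$. Hence the convergence in shape holds in $X$. Applying $Q_1$ to it shows that $m(n+1)-m(n)\to0$.

Finally, let
$$\bar m(t)=\int\big(u^{\rm H}(t,x)-\mathbf 1_{x<0}\big)\,dx-2t.$$
The same inequalities give $\bar m=m+O(1)$. Changing variables to the level $v=u^{\rm H}$,
$$\bar m'(t)=\int f(u^{\rm H})\,dx-2=\int_0^1\frac{f(v)}{|u^{\rm H}_x|}\,dv-2,$$
which is nondecreasing by steepness. A convex function that is $O(\log t)$ has derivative $O(t^{-1}\log t)$. This gives the last condition in (T).

Theorem 4 now applies, and we pass to real times as in §9.3. ∎
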